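# Ramanujan's series for 1/π: supercongruences and p-adic L-values

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Zudilin's conjectured supercongruence modulo $p^3$ for every hypergeometric Ramanujan series for $1/\pi$, at split and inert primes alike, and for truncations of every length $pN$. For convergent rational series we prove the conjecture of Zhao and Guillera that the next term is a fixed rational multiple of a $p$-adic Dirichlet $L$-value. We also prove congruences modulo $p^2$ for the hypergeometric two-variable series of Sun and Wang–Yang.

## 1. Introduction

Ramanujan's series come in four levels $\ell$. Put $C=4c$ and $A_n=C^n(\tfrac12)_n(s)_n(1-s)_n/n!^3$, with the following data.

| $\ell$ | $s$ | $c$ | $A_n$ | elliptic curve $E_u$ |
|---|---|---|---|---|
| 1 | 1/6 | 432 | $(6n)!/((3n)!\,n!^3)$ | $y^2+xy=x^3-u$ |
| 2 | 1/4 | 64 | $(4n)!/n!^4$ | $y^2+xy=x^3+ux$ |
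| 3 | 1/3 | 27 | $(2n)!\,(3n)!/n!^5$ | $y^2+xy+uy=x^3$ |
| 4 | 1/2 | 16 | $(2n)!^3/n!^6$ | $y^2+xy+uy=x^3+ux^2$ |

A **Ramanujan series** is an identity
$$\sum_{n\ge0}A_n(a+bn)t_0^n=\frac{\mu}{\pi},\qquad a,b,\mu\in\overline{\mathbb Q},\quad\mu\ne0,$$
where $t_0=u_0(1-cu_0)\ne0,1/C$ and $E_{u_0}$ has complex multiplication (CM). A divergent series is interpreted by analytic continuation. Put
$$S(N)=\sum_{n<N}A_n(a+bn)t_0^n .$$
The series is **rational** if $t_0,a,b,\mu^2\in\mathbb Q$. Then $i\mu\in\mathbb Q\sqrt\Delta$, where $\Delta$ is 1 or a fundamental discriminant, and we put $\chi=\left(\frac\Delta\cdot\right)$.

### Previous results

Extending observations of Van Hamme [VH], Zudilin [Z] conjectured that rational series satisfy
$$S(p)\equiv a\chi(p)p\pmod{p^3}.\tag{1}$$
Zhao and Guillera conjectured that the next term is a fixed rational multiple of $L(3-p,\chi)p^3$, the reduction of a $p$-adic $L$-value; see [G2, CG]. Versions for longer truncations were conjectured in [Sw, S2, GZ, G3]. The best results known to us are the following.

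* Congruence (1) was proved for individual series by hypergeometric identities or WZ pairs; see [Z, Sw].
* General congruences modulo $p^2$ were proved by Chisholm, Deines, Long, Nebe and Swisher [CDLNS]; see also [BRSTT].
* Beukers [Be] proved general congruences of type (1) modulo $p^3$ for primes that split in the CM field. He left the inert primes open.
* Longer truncations [GZ] and the term modulo $p^4$ [S1] were known for particular series.

### New results

Fix an embedding $\overline{\mathbb Q}\subset\overline{\mathbb Q}_p$. Call $p$ **good** if:

* $p\ge5$ and $t_0$ is a unit;
* $t_0,a,b,i\mu$ lie in an unramified extension of $\mathbb Q_p$, whose Frobenius we denote by $\sigma$;
* $a$ and $b/\sqrt{1-Ct_0}$ are integral.

All but finitely many primes are good. For the 44 rational series tabulated in [G1], every $p\ge5$ not dividing the denominator of $t_0$ is good, by inspection.

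**Theorem A.** *For every Ramanujan series, every good $p$ and every $N\ge1$,*
$$S(pN)\equiv\frac{i\mu}{\sigma(i\mu)}\,p\,\sigma(S(N))\pmod{p^3N^3A_N}.$$
*For a rational series this reads $S(pN)\equiv\chi(p)pS(N)\pmod{p^3N^3A_N}$.*

The case $N=1$ is (1). The case $N=p^{k-1}$ gives the Dwork-type congruences modulo $p^{3k}$.

Let $A(x)$ be the interpolation of $A_n$ by gamma functions. Write
$$L_p(2,\chi)=\lim_{k\to\infty}L\bigl(2-(p-1)p^k,\chi\bigr)\in\mathbb Z_p$$
for the Kubota–Leopoldt value. It is congruent to $L(3-p,\chi)$ modulo $p$.

**Theorem B.** *For every convergent rational Ramanujan series there is an $r\in\mathbb Q$ with both of the following properties.*

1. *The coefficient of $\epsilon^3$ in*
$$\mathcal S(\epsilon)=\sum_{n\ge0}A(n+\epsilon)\bigl(a+b(n+\epsilon)\bigr)t_0^n|t_0|^\epsilon$$
*equals $rL(2,\chi)$.*
2. *For every good $p\ge7$ with $\operatorname{ord}_p(1-Ct_0)$ even, and every $N\ge1$,*
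$$\frac{\chi(p)pS(N)-S(pN)}{p^3N^3A_Nt_0^N}\equiv rL_p(2,\chi)\pmod{pN}.$$

Letting $N\to0$ $p$-adically gives an exact formula for $rL_p(2,\chi)$. For $\ell\ge2$, part 1 is essentially due to Guillera and Rogers [GR].

For Ramanujan's best-known series we find $r=480\cdot99^2$. Hence, for all primes $p\ge7$ other than 11 and 29,
$$\sum_{n<p}\frac{(4n)!}{n!^4}\,\frac{1103+26390n}{396^{4n}}\equiv1103\left(\frac{-2}{p}\right)p-\frac5{1089}L(3-p,\chi_{-8})\,p^3\pmod{p^4}.$$

Theorem C, in §7, treats two-variable series. We do not treat series for $1/\pi^2$ or series with Apéry-like coefficients.

### Method

As in Wang and Yang [WY], we work on a product of two elliptic curves. There a Ramanujan series is a divisor class, so it is a Frobenius eigenvector. An exact telescoping identity relates Frobenius to truncation. Its error term is a syntomic regulator, which leads to $K_3(\mathbb Q(\sqrt\Delta))$.

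The link between Frobenius and truncated series goes back to Dwork and was developed by Beukers and Vlasenko. We also use Gosper's reduction, Guillera's shift $n\mapsto n+\epsilon$, Inose's elliptic fibration, and toric symbols in the manner of Doran and Kerr. Asakura has related syntomic regulators to other $p$-adic hypergeometric functions.

## 2. The elliptic family

Put $t=u(1-cu)$ and $w=1-2cu$, so that $w^2=1-Ct$ and $dt=w\,du$. Put
$$\theta=t\frac d{dt},\qquad D=t\frac d{du}=w\theta,\qquad P(x)=C(x+\tfrac12)(x+s)(x+1-s),$$
and $\mathscr L=\theta^3-tP(\theta)$. Then $(n+1)^3A_{n+1}=P(n)A_n$. With $e=cs(1-s)$,
$$w\mathscr L=D^3-4etD-2etw,\tag{2}$$
which is the symmetric square of $D^2-et$.

Let $F=\sum A_nt^n$ and $F_N=\sum_{n<N}A_nt^n$. Let $\Pi_n(x)=A(x+n)/A(x)$, a rational function, and put
$$\psi(\epsilon)=\sum_{n\ge0}\Pi_n(\epsilon)t^{n+\epsilon}=\sum_k\psi_k\epsilon^k.$$
The recurrence gives
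$$\mathscr LF_N=-N^3A_Nt^N,\qquad\mathscr L\psi(\epsilon)=\epsilon^3t^\epsilon.\tag{3}$$

The curve $E=E_u$ has discriminant $u^\ell(1-cu)$, so it is smooth over $\mathcal B=\operatorname{Spec}\mathbb Z[\frac16,u,\frac1t]$. Let $\omega$ be its standard invariant differential. Put
$$f={}_2F_1(s,1-s;1;cu),\qquad\tau=\frac{i}{\sqrt\ell}\frac{f(1/c-u)}{f(u)},\qquad q=e^{2\pi i\tau}.$$
We use these classical facts [BBG, Coo]:

* $q\in u+u^2\mathbb Z[\frac16][[u]]$, $F=f^2$, and $\partial:=q\,d/dq=FD$.
* Over $\mathbb Z[\frac16]((u))$, we have $(E,\omega)\cong(\mathrm{Tate}(q^\ell),f\omega_{\rm can})$.

It follows that $\psi(\epsilon)\equiv Fq^\epsilon\pmod{\epsilon^3}$. Indeed, modulo $\epsilon^3$ both sides are solutions of $\mathscr L$ of the form $t^\epsilon(1+O(t))$.

Let $X=E\times_{\mathcal B}E$ and $H=H^1_{\rm dR}(E/\mathcal B)$. Put
$$\mathcal T=\operatorname{Sym}^2H\subset H^2_{\rm dR}(X/\mathcal B),\qquad v=\omega^2.$$
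Derivations act through the Gauss–Manin connection $\nabla$. The Tate curve gives $\langle\omega,D\omega\rangle=\pm\ell$ and $D^2\omega=et\omega$. Hence $v,Dv,D^2v$ is a basis of $\mathcal T$, and $\mathscr Lv=0$.

For $m=(m_0+m_1D+m_2D^2)v$ and a function $h$, put
$$m[h]=m_0h+m_1Dh+m_2D^2h.$$
Scale the cup product on $\mathcal T$ by a rational constant so that $(m,v)=m_2$. It is a perfect horizontal pairing. Define a section $J(h)$ of $\mathcal T$ by
$$(m,J(h))=m[h]\quad\text{for all }m.$$
By (2), $D(m[h])=(Dm)[h]+m_2\,w\mathscr Lh$. Equivalently,
$$\nabla J(h)=\mathscr Lh\cdot v\,\frac{dt}t.\tag{4}$$

Let $\mathcal P=\mathbb QF+\mathbb Q\tau F+\mathbb Q\tau^2F$. The periods of $v$ on rational cycles form $(2\pi i)^2\mathcal P$. Therefore $J(\mathcal P)$ is the rational Betti structure $\mathcal T_{\mathbb Q}$.

The space $\mathcal P$ is stable under monodromy in $u$. The involution $u\mapsto1/c-u$ sends $(F,\tau F,\tau^2F)$ to $(-\ell\tau^2F,\tau F,-F/\ell)$. So $\mathcal P$ is also stable under monodromy in $t$.

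Given a Ramanujan series, we choose $u_0$ by continuing $u=t+O(t^2)$ along the path used for $F$.

**Lemma 1.** *Let $\alpha\ne0$ be an endomorphism of $E_{u_0}$ of trace zero. Let $Z=\Gamma_\alpha-\Gamma_{-\alpha}$ be the difference of the graphs in $X_{u_0}$. Then the class $(i\mu)^{-1}(a+b\theta)v\in\mathcal T_{u_0}$ is a rational multiple of the de Rham class $[Z]$.*

*Proof.* The class $[Z]$ lies in $H\otimes H$ and corresponds to a nonzero traceless endomorphism. So it is a nonzero element of $\mathcal T$ of type $(1,1)$. Thus $[Z]$ and $v$ span $\mathrm{Fil}^1\mathcal T_{u_0}$, and
$$(a+b\theta)v=\lambda[Z]+\lambda'v$$
with $\lambda,\lambda'$ algebraic.

The periods of $[Z]$ lie in $2\pi i\mathbb Q$. Applying both sides to $F$ therefore gives
$$\frac\mu\pi=\frac{\lambda k}{2\pi i}+\lambda'F(t_0),\qquad k\in\mathbb Q.$$
Now $\pi F(t_0)=-\Omega^2/4\pi$ for a nonzero period $\Omega$ of a CM curve. By Chudnovsky [Ch], $\Omega$ and $\pi$ are algebraically independent. Hence $\lambda'=0$ and $\lambda k=2i\mu$. ∎

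## 3. Frobenius and truncation

Let $p\ge5$. Let $K/\mathbb Q_p$ be finite and unramified, with ring of integers $W$ and Frobenius $\sigma$. With hats denoting $p$-adic completion, put
$$R=W[u,1/t]^\wedge,\qquad\mathcal O=W[[u]],\qquad\mathcal E=W((u))^\wedge.$$
Both $R$ and $\mathcal O$ lie in $\mathcal E$. Since $R/p\to\mathcal E/p$ is injective, $R$ is closed in $\mathcal E$ and $R\cap p^k\mathcal E=p^kR$.

Fix $u_*\in\mathcal B(W)$. Let $\phi$ be the $\sigma$-semilinear Frobenius lift on these rings with
$$\phi(u)=\kappa u^p,\qquad\kappa=\sigma(u_*)/u_*^p\in1+pW.$$
Evaluation at $u_*$ intertwines $\phi$ on $R$ with $\sigma$ on $W$.

Let $\Phi$ be the $\phi$-semilinear crystalline Frobenius on $H_R$ and $\mathcal T_R$. It is horizontal and satisfies $(\Phi m,\Phi m')=p^2\phi((m,m'))$.

**Proposition 2.** *There are elements $g_N\in\mathcal T_R$, for $N\ge0$, such that:*

* *(a) $J(F_{pN})-\Phi J(F_N)=p^3N^3A_N\,\phi(t)^Ng_N$;*
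* *(b) $g_N\equiv g_0\pmod N$, and this holds modulo $pN$ if $p\ge7$;*
* *(c) $\nabla g_0=-(1-p^{-3}\Phi)(v\,dt/t)$.*

*Proof.* Write $\mathcal O\langle x\rangle$ for the $p$-adic completion of $\mathcal O[x]$. Let $\nu=3$ if $p=5$, and $\nu=4$ otherwise. Consider the subring
$$\mathcal A=\mathcal O[px]+p^\nu\mathcal O\langle x\rangle.$$

**Step 1: interpolating $A_{pn}/A_n$.** Write $A_n=\prod(d_jn)!/\prod(d_j'n)!$, where $\sum d_j=\sum d_j'$. Then $A_{pn}=A_n\gamma(n)$, with
$$\gamma(x)=\prod\Gamma_p(d_jpx)\Big/\prod\Gamma_p(d_j'px).$$
On $p\mathbb Z_p$ we have [Ro, VII.1.5]
$$\log\Gamma_p(x)=\lambda_0x-\sum_{k\ge1}\frac{\lambda_kx^{2k+1}}{2k(2k+1)},\qquad\lambda_k=\int_{\mathbb Z_p^\times}z^{-2k}dz\quad(k\ge1).$$
These Volkenborn integrals satisfy $p\lambda_k\in\mathbb Z_p$, and $\lambda_1\in\mathbb Z_p$ because $p\ge5$.

The linear terms cancel in $\log\gamma$. The cubic term lies in $p^3x^3\mathbb Z_p$. For $k\ge2$, the coefficient of $x^{2k+1}$ has valuation at least $2k-\operatorname{ord}_p(2k(2k+1))\ge\nu$. Hence
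$$\gamma\in\mathcal A,\qquad\gamma(x)=1+\gamma_3x^3+O(x^4).$$
Moreover,
$$\gamma(\epsilon)\Pi_{pn}(p\epsilon)=\Pi_n(\epsilon)\gamma(n+\epsilon).\tag{5}$$
This holds at all integers $\epsilon\ge0$. After clearing denominators, it holds identically by Strassmann's theorem.

**Step 2: telescoping.** Put $\rho=t^p/\phi(t)\in1+p\mathcal O$. For $Q\in\{1,x,x^2\}$ define
$$U_Q(x)=\gamma(x)\rho^x\sum_{j=0}^{p-1}\Pi_j(px)\,t^j\,Q(px+j).$$
We have $\rho^x\in\mathcal A$, and $\Pi_j(px)\in\mathbb Z_p[[px]]$ for $j<p$. So $U_Q\in\mathcal A$.

Define
$$\delta G(x)=\phi(t)P(x)G(x+1)-x^3G(x).$$
The polynomial $\delta x^k$ has degree $k+3$ and unit leading coefficient $C\phi(t)-1$. Thus $1,x,x^2,\delta1,\delta x,\dots$ is a basis of $\mathcal O[x]$.

Modulo $p^3$, the series $U_Q$ has degree at most 2. If $p\ge7$, it has degree at most 3 modulo $p^4$. Consequently
$$U_Q=Q_0+Q_1x+Q_2x^2+p^3\delta G_Q,\qquad Q_j\in\mathcal O,\quad G_Q\in\mathcal O\langle x\rangle,$$
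and $G_Q$ is constant modulo $p$ if $p\ge7$.

Put $M_Q(h)=\sum_jQ_j\,\phi(\theta^jh)$. Grouping the terms of $Q(\theta)F_{pN}$ in blocks of length $p$ gives $\sum_{n<N}A_n\phi(t)^nU_Q(n)$. The part involving $\delta G_Q$ telescopes, so
$$Q(\theta)F_{pN}=M_Q(F_N)+p^3N^3A_N\phi(t)^NG_Q(N).\tag{6}$$
The same computation for the full deformed series, using (5), gives
$$\gamma(\epsilon)\,Q(\theta)\psi(p\epsilon)=M_Q(\psi(\epsilon))-p^3\epsilon^3\phi(t)^\epsilon G_Q(\epsilon).\tag{7}$$
This is an identity of power series in $\epsilon$ over the domain $K[[u]][\log u]$, where $\phi(\log u)=p\log u+\log\kappa$.

**Step 3: identifying Frobenius.** Let $\eta=\partial\omega_{\rm can}$, which is horizontal. For the lift $q\mapsto q^p$, Frobenius multiplies $\omega_{\rm can}$ by $p$ and fixes $\eta$ [K, Appendix 2]. Taylor's formula for a change of lift gives
$$\Phi\eta=\eta,\qquad\Phi\omega_{\rm can}=p\,\omega_{\rm can}+\log\bigl(\phi(q)/q^p\bigr)\,\eta.$$
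So $\eta'=\eta\log q-\omega_{\rm can}$ satisfies $\Phi\eta'=p\eta'$.

For $j\le2$ we have $(\partial^j(\omega_{\rm can}^2),J(h))=\partial^j(h/F)$. Together with $\psi(\epsilon)\equiv Fq^\epsilon$, this gives
$$J(\psi_0)=2\eta^2,\qquad J(\psi_1)=2\eta\eta',\qquad J(\psi_2)=\eta'^2.$$
Hence $\Phi J(\psi_k)=p^kJ(\psi_k)$ for $k\le2$. Comparing with (7) modulo $\epsilon^3$, we obtain
$$M_Q(h)=\bigl(Q(\theta)v,\Phi J(h)\bigr)\tag{8}$$
for $h=\psi_0,\psi_1,\psi_2$.

Both sides of (8) are linear forms in $\phi(h),\phi(\theta h),\phi(\theta^2h)$ with coefficients in $\mathcal O$. The Wronskian of $\psi_0,\psi_1,\psi_2$ is nonzero, so (8) holds for all $h$.

**Step 4: conclusion.** Since $w\in\mathcal O^\times$, we can define $g_N$ in the $\mathcal O$-span of $v,Dv,D^2v$ by
$$(Q(\theta)v,g_N)=G_Q(N),\qquad Q=1,x,x^2.$$
Then (6) and (8) give (a) over $\mathcal E$. Property (b) also holds over $\mathcal E$, by the properties of $G_Q$.

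The left side of (a) lies in $\mathcal T_R$, so $g_N\in\mathcal T_R$ for $N\ge1$. Hence $g_0=\lim g_{p^k}$ lies in $\mathcal T_R$, and (a) and (b) hold over $R$.

Finally, the coefficient of $\epsilon^3$ in (7) says that
$$-g_0=(1-p^{-3}\Phi)J(\psi_3)+p^{-3}\gamma_3J(\psi_0).$$
Now (c) follows from (4), because $\mathscr L\psi_3=1$ and $\mathscr L\psi_0=0$. ∎

The Hasse invariant is not inverted in $R$. This is why supersingular points, and hence inert primes, need no separate treatment.

## 4. Proof of Theorem A

Choose an unramified $K$ containing $t_0,a,b,i\mu$, and put $w_0=w(u_0)$. The class
$$m=(a+b\theta)v=\bigl(a+(b/w_0)D\bigr)v\in\mathcal T_{u_0}$$
is integral, and $S(N)=m[F_N]$.

The curve $E_{u_0}$ has good reduction, so its endomorphisms are defined over an unramified extension of $K(w_0)$. After enlarging $K$, we may assume that $\alpha$ is defined over $K(w_0)$. We may also assume that this field is either $K$ or a ramified quadratic extension of $K$.

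**Case 1: $w_0\in K$.** Take $u_*=u_0$. Crystalline Frobenius multiplies divisor classes by $p$, and these classes agree with the de Rham classes [BO, §§2–3]. So, by Lemma 1, $\mathfrak c=m/(i\mu)$ satisfies $\Phi\mathfrak c=p\mathfrak c$. At $u_*$ we get
$$(\mathfrak c,\Phi J(F_N))=p^{-1}(\Phi\mathfrak c,\Phi J(F_N))=p\,\sigma(\mathfrak c[F_N]).$$
Pairing Proposition 2(a) with $m$ gives
$$S(pN)-\frac{i\mu}{\sigma(i\mu)}\,p\,\sigma(S(N))=p^3N^3A_N\,\sigma(t_0)^N\,(m,g_N(u_*)).\tag{9}$$
The last factor is integral, which proves the theorem in this case.

**Case 2: $K(w_0)/K$ is ramified.** Take $u_*=1/(2c)$. Then $\operatorname{ord}_p(u_0-u_*)=\operatorname{ord}_pw_0\ge\frac12$.

As $p\ge5$, the maximal ideal of $K(w_0)$ has topologically nilpotent divided powers. The Taylor series of $\nabla$ therefore identifies the integral fibres at $u_0$ and $u_*$. This is their identification through the crystalline cohomology of the common reduction.

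Extend $m$ to a horizontal section $m(u)$ and put $m_*=m(u_*)$. Then $m_*$ is integral, and $m_*/(i\mu)$ is a rational multiple of the crystalline class of the reduction of $Z$. In particular, $m_*$ is defined over $W$. The argument of Case 1 proves the required congruence with $m_*[F_M]$ in place of $S(M)$, for $M=N$ and $M=pN$.

Since $A_{pN}/A_N$ is a unit, it remains to show that
$$S(M)\equiv m_*[F_M]\pmod{p^2M^3A_M}\quad\text{for all }M\ge1.\tag{10}$$
By (3) and (4),
$$S(M)-m_*[F_M]=M^3A_M\sum_{k\ge1}h^{(k-1)}(u_0)\frac{(u_*-u_0)^k}{k!},\qquad h(u)=(m(u),v)\,t^{M-1}w.$$
All derivatives of $h$ at $u_0$ are integral. Since $(m,v)=0$ at $u_0$, we have $h(u_0)=0$, and $w_0$ divides $h'(u_0)$. Also $k/2-\operatorname{ord}_p(k!)\ge3/2$ for $k\ge3$.

So the sum has valuation at least $3/2$. It lies in the unramified field $K$, so its valuation is at least 2. This proves (10). ∎

## 5. A motivic class

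For a regular scheme $Y$, write $H^j_{\mathcal M}(Y,n)=K_{2n-j}(Y)^{(n)}_{\mathbb Q}$. The de Rham regulator sends a symbol $\{f_1,f_2,f_3\}$ to $\pm\, d\log f_1\wedge d\log f_2\wedge d\log f_3$.

**Proposition 3.** *There is a class $\xi\in H^3_{\mathcal M}(X,3)$ with de Rham regulator $\frac{dt}t\wedge v$.*

*Proof for $\ell=2,3,4$.* The point $(0,0)$ generates a subgroup $G$ of order $\ell$. Give $E/G$ the differential that pulls back to $\omega$. Vélu's formulas give the following invariants.

| $\ell$ | $c_4(E)$ | $c_4(E/G)$ |
|---|---|---|
| 2 | $1-48u$ | $1+192u$ |
| 3 | $1-24u$ | $1+216u$ |
| 4 | $1-16u+16u^2$ | $1+224u+256u^2$ |

In each case
$$w=\frac{\ell^2c_4(E)-c_4(E/G)}{\ell^2-1},\qquad\text{that is,}\qquad wF^2=\frac{\ell^2E_4(\ell\tau)-E_4(\tau)}{\ell^2-1}.\tag{11}$$
This is an Eisenstein series of weight 4 with rational constant terms at all cusps.

By Beilinson's theorem on the Eisenstein symbol, the 3-form attached to any such series of level $n\ge3$ is the de Rham regulator of a motivic class. The class lives on the square of the universal elliptic curve over $\mathbb Z[1/n]$; see [Bei] and [BK, §§1, 3].

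Apply this with $n=12$, pull back to a finite étale cover of $\mathcal B$, and take the trace. The resulting form is a nonzero rational multiple of $w\frac{du}t\wedge v=\frac{dt}t\wedge v$.

*Proof for $\ell=1$.* Here $wF^2=E_6/\sqrt{E_4}$ is not an Eisenstein series, so we construct a symbol directly.

In the coordinates $12x+1$ and $12(2y+x)$, the curve $E$ becomes
$$3y^2=h(x):=x^3-3x+2w,\qquad\omega=dx/y.$$
Let $(x_1,y_1),(x_2,y_2)$ be the corresponding coordinates on $X$. Put $z=(y_2/y_1)^2$ and $k=\mathbb Q(X)(\lambda)$, where $\lambda^3=z$.

Since $h(x_2)=zh(x_1)$, the functions $\varrho=\lambda x_1-x_2$ and $\varsigma=\lambda^2h'(x_1)-h'(x_2)$ satisfy
$$\varsigma^2=-3\varrho^4+18(\lambda^2+1)\varrho^2+24w(1-z)\varrho+9(\lambda^2-1)^2.$$
Put $\tilde u=-t(1-z)^2/z$ and $\tilde w=1-864\tilde u$. The quartic has a rational point at $\varrho=0$, and its classical invariants are $6^4\lambda^2$ and $-2\cdot6^6z\tilde w$. So it is isomorphic over $\mathbb Q(u,\lambda)$ to
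$$\mathsf Y^2=\mathsf X^3-432\lambda^2\mathsf X+3456z\tilde w,\qquad\text{with }d\mathsf X/\mathsf Y=\pm d\varrho/\varsigma.$$
Setting $\mathsf X=12\lambda\tilde x$ and $\mathsf Y=72(y_2/y_1)\tilde y$ gives a $k$-point of $E_{\tilde u}$. Let $\tilde\omega=d\tilde x/\tilde y$. We have
$$\frac{d\varrho}\varsigma\equiv-\frac{\lambda\,dx_1}{h'(x_2)}\pmod{du,dz},\qquad\frac{dz}z\equiv\frac{h'(x_2)\,dx_2}{3y_2^2}\pmod{du,dx_1}.$$
Hence $\frac{dz}z\wedge\tilde\omega\equiv\pm2v\pmod{du}$.

Write this point as $(x,y)$ in the original model $y^2+xy=x^3-\tilde u$. Put
$$f_1=-\frac{\tilde u}{xy},\quad f_2=\frac{x^2}y,\quad f_3=-\frac yx,\quad f_4=\frac1{1-z},\quad f_5=\frac{-z}{1-z}.$$
Then
$$f_1+f_2+f_3=1,\qquad f_4+f_5=1,\qquad f_1f_2^2f_3^3f_4f_5=t.$$
Let $\xi_0=\{f_5/f_4,\ f_1/f_3,\ f_2/f_3\}\in K_3^M(k)_{\mathbb Q}$. Differentiating $\tilde u=x^3-xy-y^2$ gives
$$d\log(f_1/f_3)\wedge d\log(f_2/f_3)=-\frac{dx\wedge dy}{\tilde u}=-\frac{d\tilde u}{\tilde u}\wedge\tilde\omega.$$
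Therefore $d\log\xi_0=\pm2\frac{dt}t\wedge v$.

We claim that $\xi_0$ has zero tame symbol at every discrete valuation of $k$ for which $t$ is a unit. If no $f_j$ has a pole, then all $f_j$ are units and the claim is clear.

Otherwise, in one of the blocks $\{f_1,f_2,f_3\}$ and $\{f_4,f_5\}$ the minimal valuation is negative. It is then attained at least twice. Up to sign, $\xi_0$ does not depend on which member of a block is used as the denominator, so we use one of minimal valuation.

* If the minimum is attained exactly twice, one entry of $\xi_0$ is a unit with residue $-1$.
* If it is attained three times, two entries are units whose residues have sum $-1$.

In both cases the tame symbol is torsion, in the second case by the Steinberg relation. This proves the claim.

The norm of $\xi_0$ to $\mathbb Q(X)$ is therefore unramified at all codimension-one points of $X$, including those of positive characteristic. Its $d\log$ is $\pm6\frac{dt}t\wedge v$.

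In the weight-3 part of the Gersten–Quillen spectral sequence [So], the remaining obstructions to lifting it to $X$ lie in subquotients of $\bigoplus_{\operatorname{codim}x=j}K_2(k(x))_{\mathbb Q}^{(3-j)}$ for $j\ge2$. These groups vanish, since $K_2$ of a field has weight 2. So the norm lifts to $H^3_{\mathcal M}(X,3)$, and we rescale it. ∎

## 6. Proof of Theorem B

In this section each sign $\pm$ depends only on conventions. It is independent of the series and of $p$.

### 6.1. Results used

**(R1)** There are regulators $r_\infty$ to real Deligne cohomology and, for smooth $W$-schemes, $r_p$ to rigid syntomic cohomology. They lift the de Rham regulator and commute with pullbacks and projective pushforwards; see [Bes, DM] for $r_p$. Their targets are computed by the shifted cones of
$$\mathrm{Fil}^nR\Gamma_{\rm dR}\to R\Gamma(\mathbb C/\mathbb R(n))\qquad\text{and}\qquad1-p^{-n}\Phi:\mathrm{Fil}^nR\Gamma_{\rm dR}\to R\Gamma_{\rm rig}.$$
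For $Y$ smooth and projective of relative dimension less than $n$, we thus identify the targets in degree $j$ with $H^{j-1}(Y,\mathbb C/\mathbb R(n))$ and $H^{j-1}_{\rm dR}(Y_K)$.

**(R2)** (Borel.) For a number field $k$, the maps $r_\infty$ at all embeddings are jointly injective on $H^1_{\mathcal M}(k,2)=K_3(k)_{\mathbb Q}$. This space has dimension one if $k$ is imaginary quadratic. It satisfies Galois descent, and it is unchanged if $k$ is replaced by a localization of its ring of integers.

**(R3)** (Beilinson, Coleman, Gros; see [Col, BdJ, BBJR].) A root of unity $\zeta\ne1$ of order prime to $p$ has a cyclotomic element $[\zeta]\in K_3(\mathbb Q(\zeta))_{\mathbb Q}$. In our normalization its regulators are $\pm\mathrm{Li}_2(\zeta)\in\mathbb C/\mathbb R$ and $\pm(1-p^{-2}\sigma)\mathrm{Li}_{2,p}(\zeta)$, where $\mathrm{Li}_{2,p}$ is Coleman's dilogarithm. For $\Delta<0$ and $p\nmid\Delta$, the element
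$$\beta_\chi=\sum_{j\bmod|\Delta|}\chi(j)\,[e^{2\pi ij/|\Delta|}]\in K_3(\mathbb Q(\sqrt\Delta))_{\mathbb Q}$$
satisfies
$$r_\infty(\beta_\chi)=\pm\sqrt\Delta\,L(2,\chi),\qquad r_p(\beta_\chi)=\pm\sqrt\Delta\,L_p(2,\chi).$$

### 6.2. The regulators of ξ

Put $\Psi(\epsilon)=A(\epsilon)\psi(\epsilon)=\sum\Psi_k\epsilon^k$. Since $A(\epsilon)\in1+\mathbb Q\pi^2\epsilon^2+O(\epsilon^3)$, we have
$$\Psi_k\in(2\pi i)^k\mathcal P\quad(k\le2),\qquad\mathscr L\Psi_3=1.$$

**Lemma 4.** *Monodromy in $t$ changes $\Psi_3$ only by elements of $(2\pi i)^3\mathcal P$.*

*Proof.* The loop around $0$ multiplies $\Psi(\epsilon)$ by $e^{2\pi i\epsilon}$, so the claim holds for this loop. It suffices to show that $\Psi_3$ is holomorphic at $t=1/C$.

By Stirling's formula, uniformly for small complex $\epsilon$,
$$(n+\epsilon)A(n+\epsilon)C^{-n-\epsilon}=\text{const}\cdot n^{-1/2}+O(n^{-3/2}).$$
So, as $t\uparrow1/C$, the function $D\Psi(\epsilon)=\sqrt{1-Ct}\,\theta\Psi(\epsilon)$ tends uniformly to a limit independent of $\epsilon$. Hence $D\Psi_3\to0$.

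By (2), $\Psi_3$ is holomorphic in $w$ near $w=0$. Its odd part in $w$ is annihilated by the operator (2), which is nonsingular there. This odd part vanishes to order at least three, so it is zero. ∎

Write $\xi_u$ for the restriction of $\xi$ to a fibre. A superscript $\mathcal T$ denotes projection from $H^2$ to $\mathcal T$.

**Lemma 5.** *We have $r_\infty(\xi_u)^{\mathcal T}=\pm J(\Psi_3)(u)$ for $u\in\mathcal B(\mathbb C)$, and $r_p(\xi_{u_*})^{\mathcal T}=\pm g_0(u_*)$.*

*Proof.* We first derive the usual differential equations for regulators in a family. By (R1), each regulator of $\xi$ is represented by a pair $(\Omega,n)$. Here $\Omega\in\mathrm{Fil}^3$ represents $\frac{dt}t\wedge v$. The 2-cochain $n$ has coboundary $\pm\Omega$ modulo $\mathbb R(3)$, or $\pm(1-p^{-3}\Phi)\Omega$, respectively.

In the $p$-adic case, restrict to the formal completion of $X$. Use Čech–de Rham complexes built from local Frobenius lifts over $\phi$.

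The fibres have dimension two, so $\mathrm{Fil}^3$ of the relative de Rham complex is zero. Thus $n$ defines a relative cohomology class. By functoriality, this class specializes to the regulator of the fibre: at every $u$ in the complex case, and at $u_*$ in the $p$-adic case.

The Gauss–Manin connection is computed by applying the absolute differential to a lift of a relative cocycle. Projecting to $\mathcal T$, we obtain local holomorphic sections $n_\infty$ and a section $n_p\in\mathcal T_R[1/p]$ with
$$\nabla n_\infty=\pm v\,dt/t,\qquad\nabla n_p=\pm(1-p^{-3}\Phi)(v\,dt/t).$$

By (4) and Lemma 4, $n_\infty\mp J(\Psi_3)$ is a global flat section of $\mathcal T_{\mathbb C}/\mathcal T_{\mathbb R}(3)\cong\mathcal T_{\mathbb R}$. The family is not isotrivial, so this local system has no nonzero invariants. This proves the first formula.

By Proposition 2(c), the second formula follows once we show that $\mathcal T_R[1/p]$ has no nonzero horizontal section. Over $\mathcal E[1/p]$ the horizontal sections are the constant multiples of $\eta^2$, because $1\notin\partial\mathcal E[1/p]$.

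Suppose that $\eta^2$ lay in $\mathcal T_R[1/p]$. Being horizontal, it would be nonzero at $u_*$, and it is fixed by $\Phi$. Then 1 would be a Frobenius eigenvalue on $\operatorname{Sym}^2H^1$ of an elliptic curve over a finite field. This contradicts Hasse's theorem. ∎

### 6.3. An element of K₃

Take a convergent rational series. Then $\mu$ is real, so $\Delta<0$. Put $m=(a+b\theta)v$ and $\mathfrak c=\sqrt\Delta\,m$ at $u_0$. By Lemma 1, $\mathfrak c$ is a rational multiple of $[Z]$. In particular,
$$\mathfrak c[\mathcal P]\subset(2\pi i)^{-1}\mathbb Q.\tag{12}$$

Restrict $\xi_{u_0}$ to $\Gamma_\alpha$ and $\Gamma_{-\alpha}$, push forward to the point, and subtract. After rescaling by a rational number, we obtain $\beta\in H^1_{\mathcal M}(k,2)$, for a number field $k$, whose regulators are the pairings of $\mathfrak c$ with those of $\xi_{u_0}$.

For $p$ as in Theorem B we are in Case 1 of §4. The construction is then defined over $W$, and we take $u_*=u_0$. Lemma 5 gives
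$$r_\infty(\beta)=\pm\mathfrak c[\Psi_3]\in\mathbb C/\mathbb R,\qquad r_p(\beta)=\pm(\mathfrak c,g_0(u_0)).\tag{13}$$

Let $\iota\in\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$. Since $\xi$ is defined over $\mathbb Z[\frac16]$, the element $\iota\beta$ is obtained in the same way from the point $\iota u_0$ and the class $\chi(\iota)\sqrt\Delta\,(a+b\theta)v$. The point $\iota u_0$ also lies above $t_0$.

By Lemma 4 and (12), the value of $\sqrt\Delta\,(a+b\theta)\Psi_3$ at $t_0$ is independent of the branch, modulo $\mathbb R$. Hence $r_\infty(\iota\beta)=\chi(\iota)r_\infty(\beta)$ for all $\iota$. By (R2), $\iota\beta=\chi(\iota)\beta$. So $\beta$ lies in $K_3(\mathbb Q(\sqrt\Delta))_{\mathbb Q}$ and is a rational multiple of $\beta_\chi$.

Let $\mathcal S_3\in\mathbb R$ be the coefficient of $\epsilon^3$ in $\mathcal S(\epsilon)$. The series $\sqrt\Delta\,\mathcal S(\epsilon)$ equals $\mathfrak c[\Psi(\epsilon)]$, multiplied by $e^{-\pi i\epsilon}$ if $t_0<0$. So (12) gives
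$$\sqrt\Delta\,\mathcal S_3\equiv\mathfrak c[\Psi_3]\pmod{\mathbb R}.$$
Now (13) and (R3) yield a single $r\in\mathbb Q$ with
$$\mathcal S_3=rL(2,\chi),\qquad-(m,g_0(u_0))=\pm rL_p(2,\chi).\tag{14}$$
Together with (9) and Proposition 2(b), this proves Theorem B up to one universal sign.

### 6.4. Computing r and the sign

Let $\ell\ge2$. The following computation is in substance that of [GR]. Let $\tau_0$ be the value of $\tau$ at $u_0$, and put $y=\operatorname{Im}\tau_0$. At $u_0$,
$$m[Fh]=\frac\mu\pi h+\frac b{w_0}\partial h.$$
Taking $h=\tau$ in (12) shows that $b/w_0=2\mu y$.

We have $\partial^3(h/F)=wF^2\mathscr Lh$, since both operators have the same kernel and leading coefficient. The coefficient of $\epsilon^3$ in $A(\epsilon)$ is $-120\zeta(3)/(\ell(\ell+1))$. So (11) gives, modulo $\mathbb Q(2\pi i)^3\tau$,
$$\frac{\Psi_3}F\equiv\frac{\ell^{-1}I(\ell\tau)-I(\tau)}{\ell^2-1},\qquad I(\tau)=\frac{(2\pi i\tau)^3}6+120\zeta(3)+240\sum_{n\ge1}\frac{q^n}{n^3(1-q^n)}.$$

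Let
$$\mathcal Z(\tau)=\sum_{(j,k)\ne(0,0)}\frac{(\operatorname{Im}\tau)^2}{|j\tau+k|^4}.$$
Its classical Fourier expansion says that $\mathcal Z=\frac{\pi^2}{60}\operatorname{Re}\bigl(\partial I+I/(2\pi\operatorname{Im}\tau)\bigr)$. Therefore
$$rL(2,\chi)=\frac{120\,\mu y}{\pi^2(\ell^2-1)}\bigl(\mathcal Z(\ell\tau_0)-\mathcal Z(\tau_0)\bigr).\tag{15}$$

Bauer's series has $\ell=4$, $t_0=-1/64$, $(a,b)=(1,4)$, $\mu=2$ and $\tau_0=(1+\sqrt{-2})/2$. Genus theory for discriminant $-32$ evaluates the bracket in (15) as $16L(2,\chi_{-4})L(2,\chi_8)$. Since $L(2,\chi_8)=\pi^2\sqrt2/16$, we get $r=16$.

Take $p=7$ and $N=1$. As $L(-4,\chi_{-4})=5/2$, equations (9) and (14) give
$$S(7)\equiv-7\pm5\cdot7^3\pmod{7^4},$$
with the sign of (14). Summing the seven terms gives $S(7)\equiv-7+5\cdot7^3$, in agreement with [S1]. So the sign is $+$, and Theorem B is proved. ∎

For Ramanujan's series displayed in §1, we have $\ell=2$, $\mu=9801/\sqrt8$ and $\tau_0=\sqrt{-58}/2$. The bracket in (15) is $116L(2,\chi_{-8})L(2,\chi_{29})$, and $L(2,\chi_{29})=12\pi^2/29^{3/2}$. Hence $r=480\cdot99^2$ and $rA_1t_0=5/1089$. As a check, at $p=7$ both sides of the displayed congruence equal $854$ modulo $7^4$.

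## 7. Two-variable series

Write $f=\sum B_nu^n$, so that $B_n=A_n/\binom{2n}n$. Put
$$T_n=\sum_k\binom nk^2\bigl(u_1(1-cu_2)\bigr)^k\bigl(u_2(1-cu_1)\bigr)^{n-k}.$$
The Bailey–Brafman identity states that $\sum B_nT_n=f(u_1)f(u_2)$, for any value of $s$.

Let $D_j$ be $D$ in the variable $u_j$. The derivation $\vartheta=(D_1+D_2)/(1-cu_1-cu_2)$ satisfies $\vartheta T_n=nT_n$. Sun's series of types I–III and the series in [WY, Appendix B] have the form
$$\sum_nB_nT_n(a+bn)=(a+b\vartheta)\bigl(f(u_1)f(u_2)\bigr)=\frac\mu\pi.\tag{16}$$
Here $a,b,\mu$ are algebraic, $c(u_1+u_2)\ne1$, and $E_{u_1},E_{u_2}$ are isogenous CM curves.

**Theorem C.** *For every identity (16) there are algebraic numbers $\lambda_1,\lambda_2,a_1,a_2$ with $\lambda_1a_1+\lambda_2a_2=a$ such that, for all but finitely many $p$,*
$$\sum_{n<p}B_nT_n(a+bn)\equiv p\bigl(\lambda_1\sigma(a_1)+\lambda_2\sigma(a_2)\bigr)\pmod{p^2}.$$

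Sun [S2] conjectured congruences of this shape with explicit constants. We do not compute the constants case by case.

*Proof.* Let $f_p$ be the sum of the terms of $f$ of degree less than $p$. Regard
$$\sum_{n<p}B_nT_n-f_p(u_1)f_p(u_2)$$
as a polynomial in $s,u_1,u_2$ with $p$-integral coefficients. It vanishes at the integers $-p<s\le p$, where the series terminate. Two of these integers are congruent to our $s$ modulo $p$. So for our $s$ the polynomial is divisible by $p^2$.

The proof of Proposition 2(a) applies to $(u,B_n,H,\omega)$ in place of $(t,A_n,\mathcal T,v)$, as follows.

* Step 1 is unchanged, since $B_n$ is a balanced factorial ratio.
* In Step 2, use $\delta G=\phi(u)c(x+s)(x+1-s)G(x+1)-x^2G(x)$. The remainder is linear and the quotient is divisible by $p^2$.
* In Step 3, normalize $\langle\omega,D\omega\rangle=1$, so that $J(h)=hD\omega-(Dh)\omega$. Then $J(f)=\eta$ and $J(f\log q)=\eta'$.

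For $N=1$ this gives $J(f_p)\equiv\Phi J(1)\pmod{p^2}$ over $R$. For all but finitely many $p$ we may take $u_*=u_1$ and $u_*=u_2$ in turn. Thus, in $H_{u_1}\otimes H_{u_2}$,
$$J(f_p)\otimes J(f_p)\equiv\Phi\bigl(J(1)\otimes J(1)\bigr)\pmod{p^2}.\tag{17}$$

The subspace $\mathrm{Fil}^1$ is spanned by $\omega_1\otimes\omega_2$ and the divisor classes $\mathfrak c_1,\mathfrak c_2$ attached to two independent isogenies. As in Lemma 1, Chudnovsky's theorem and (16) force
$$(a+b\vartheta)(\omega_1\otimes\omega_2)=\lambda_1\mathfrak c_1+\lambda_2\mathfrak c_2$$
with $\lambda_1,\lambda_2$ algebraic.

Put $a_j=(\mathfrak c_j,J(1)\otimes J(1))$, so that $\lambda_1a_1+\lambda_2a_2=a$. Pairing (17) with $\lambda_1\mathfrak c_1+\lambda_2\mathfrak c_2$ and using $\Phi\mathfrak c_j=p\mathfrak c_j$ proves the theorem. ∎

## References

* [BBG] B. Berndt, S. Bhargava, F. Garvan, *Ramanujan's theories of elliptic functions to alternative bases*, Trans. AMS 347 (1995).
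* [BBJR] A. Besser, P. Buckingham, R. de Jeu, X.-F. Roblot, *On the p-adic Beilinson conjecture for number fields*, Pure Appl. Math. Q. 5 (2009).
* [BdJ] A. Besser, R. de Jeu, *The syntomic regulator for the K-theory of fields*, Ann. Sci. ENS 36 (2003).
* [Be] F. Beukers, *Supercongruences using modular forms*, Algebra Number Theory 20 (2026); arXiv:2403.03301.
* [Bei] A. Beilinson, *Higher regulators of modular curves*, Contemp. Math. 55 (1986).
* [Bes] A. Besser, *Syntomic regulators and p-adic integration I*, Israel J. Math. 120 (2000).
* [BK] K. Bannai, G. Kings, *p-adic elliptic polylogarithm, p-adic Eisenstein series and Katz measure*, Amer. J. Math. 132 (2010).
* [BO] P. Berthelot, A. Ogus, *F-isocrystals and de Rham cohomology I*, Invent. Math. 72 (1983).
* [BRSTT] A. Babei, M. Roy, H. Swisher, B. Tobin, F.-T. Tu, *Supercongruences arising from Ramanujan–Sato series*, arXiv:2408.08844.
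* [CDLNS] S. Chisholm, A. Deines, L. Long, G. Nebe, H. Swisher, *p-adic analogues of Ramanujan type formulas for 1/π*, Mathematics 1 (2013).
* [CG] H. Cohen, J. Guillera, *Rational hypergeometric Ramanujan identities for 1/π^c: survey and generalizations*, arXiv:2101.12592.
* [Ch] G. V. Chudnovsky, *Contributions to the Theory of Transcendental Numbers*, AMS, 1984.
* [Col] R. Coleman, *Dilogarithms, regulators and p-adic L-functions*, Invent. Math. 69 (1982).
* [Coo] S. Cooper, *Ramanujan's Theta Functions*, Springer, 2017.
* [DM] F. Déglise, N. Mazzari, *The rigid syntomic ring spectrum*, J. Inst. Math. Jussieu 14 (2015).
* [G1] J. Guillera, *Bilateral Ramanujan-like series for 1/π^k and their congruences*, arXiv:1908.05123.
* [G2] J. Guillera, *On p-adic expansions of Ramanujan-like series*, arXiv:1910.01961.
* [G3] J. Guillera, *Heuristic derivation of Zudilin's supercongruences for rational Ramanujan series*, arXiv:2312.16827.
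* [GR] J. Guillera, M. Rogers, *Ramanujan series upside-down*, J. Aust. Math. Soc. 97 (2014).
* [GZ] V. Guo, W. Zudilin, *Dwork-type supercongruences through a creative q-microscope*, J. Combin. Theory Ser. A 178 (2021).
* [K] N. Katz, *p-adic properties of modular schemes and modular forms*, Lecture Notes in Math. 350, 1973.
* [Ro] A. Robert, *A Course in p-adic Analysis*, Springer, 2000.
* [S1] Z.-W. Sun, *A refinement of a congruence result by van Hamme and Mortenson*, Illinois J. Math. 56 (2012).
* [S2] Z.-W. Sun, *Open conjectures on congruences*, arXiv:0911.5665; *New series for powers of π and related congruence conjectures*, arXiv:1911.05456.
* [So] C. Soulé, *Opérations en K-théorie algébrique*, Canad. J. Math. 37 (1985).
* [Sw] H. Swisher, *On the supercongruence conjectures of van Hamme*, Res. Math. Sci. 2 (2015).
* [VH] L. Van Hamme, *Some conjectures concerning partial sums of generalized hypergeometric series*, in *p-adic Functional Analysis*, Dekker, 1997.
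* [WY] L. Wang, Y. Yang, *Ramanujan-type 1/π-series from bimodular forms*, arXiv:2003.02572.
* [Z] W. Zudilin, *Ramanujan-type supercongruences*, J. Number Theory 129 (2009).
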